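\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\dg}{\rightsquigarrow}

\title[Configurations on surfaces and the Betti numbers of $\M_{g,n}$]{Cohomology representations of configurations on surfaces and the asymptotic Betti numbers of $\M_{g,n}$}
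\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We locate the rational cohomology of the moduli space $\M_{g,n}$ for fixed $g\ge5$ and $n\to\infty$. For each $k\ge0$, the Betti number in degree $3g-3+n-k$ is asymptotic to a positive constant times the absolute value of the Harer--Zagier Euler characteristic. The Betti numbers above the middle degree $3g-3+n$ are of smaller order. For $g\ge6$ this accounts for almost all of the cohomology, and the limiting distribution of $k$ tends to the Poisson law of mean one as $g\to\infty$.

The proof regards the cohomology of the configuration spaces of a surface as a sequence of representations of the mapping class group. We show that matrices over the group ring have asymptotically at least their von Neumann rank on these representations. This reduces the problem to the known $\ell^2$-Betti numbers of the mapping class group.
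\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Let $\M_{g,n}$ be the moduli space of smooth curves of genus $g\ge2$ with $n$ marked points. Harer and Zagier \cite{HZ} showed that its orbifold Euler characteristic $\chi_{g,n}$ satisfies
\[
|\chi_{g,n}|=\frac{(2g-3+n)!}{2g\,(2g-2)!}\,|B_{2g}|.
\]
For fixed $g$ this has order $n^{2g-3}\,n!$, so $\M_{g,n}$ has a great deal of rational cohomology. The Euler characteristic does not say in which degrees it lies. It lies in degrees at most $4g-4+n$ by \cite{Harer}, and in any fixed degree it grows only polynomially \cite{JR}.

Bibby, Chan, Gadish and Yun \cite{BCGY,BCGY2} study the top weight part of this cohomology through configuration spaces of graphs, viewed as representations of $\operatorname{Out}(F_g)$. By \cite[Lemma 2.4]{BCGY} and \cite[Theorem 1.1]{BCGY2}, that part has dimension $O(n^{g-1}n!)$, a vanishing proportion of the whole for $g\ge3$. Here we follow the same plan with the surface in place of the graph, and treat all weights at once.

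\begin{thm}\label{thm:main}
Fix $g\ge5$. There are constants $c_{g,k}\ge1/k!$, for $k\ge0$, such that for every fixed integer $k$
\[
\lim_{n\to\infty}\frac{\dim H^{3g-3+n-k}(\M_{g,n};\Q)}{|\chi_{g,n}|}=
\begin{cases}c_{g,k}&k\ge0,\\0&k<0.\end{cases}
\]
If $g\ge6$, the convergence holds in $\ell^1(\Z)$, and the $c_{g,k}$ decay exponentially in $k$. As $g\to\infty$, we have $c_{g,k}\to e/k!$ and $\sum_kc_{g,k}\to e^2$.
\end{thm}

Thus, up to lower order terms, the cohomology of $\M_{g,n}$ stops at its complex dimension $3g-3+n$, as that of an affine variety does. This is $g-1$ degrees below Harer's bound. For large $g$ and much larger $n$, the distance from the degree of a random class to $3g-3+n$ is close to a Poisson variable of mean one.

The theorem has two limitations. It does not cover $2\le g\le4$ (see Remark \ref{rmk:genus}). And we have no closed formula for $c_{g,k}$: it is a limit of normalized Betti numbers of configuration spaces (Corollary \ref{cor:constants}).

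The proof has four steps.

\subsubsection{Reduction to configurations on a punctured surface}
Let $\Sigma$ be a closed oriented surface of genus $g$, let $X_0=\Sigma\setminus\{x_0\}$, and let $\Gamma$ be the mapping class group of $(\Sigma,x_0)$. The fiber of $\M_{g,N+1}\to\M_{g,1}$ is $\Conf_N(X_0)$, so we need the cohomology of $\Gamma$ with coefficients in the cohomology of this fiber. For a matrix $B$ over $\Q\Gamma$, write $\rk(B\,|\,E)$ for its rank on a representation $E$, and $\rk^{(2)}B$ for its von Neumann rank on $\ell^2\Gamma$.

\begin{thm}\label{thm:rank}
Fix $g\ge5$ and $q\ge0$, and let $E=H^{N-q}(\Conf_N(X_0);\Q)$. For every matrix $B$ over $\Q\Gamma$,
\[
\liminf_{N\to\infty}\ \frac{\rk(B\,|\,E)}{\dim E}\ \ge\ \rk^{(2)}B.
\]
\end{thm}

By work of Gromov and McMullen, the $\ell^2$-Betti numbers of $\Gamma$ vanish outside degree $3g-2$. Theorem \ref{thm:rank} transfers this vanishing to $H^*(\Gamma;E)$.

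\subsubsection{Cancellation in the Totaro complex}
The standard complex computing the cohomology of $\Conf_N(X_0)$ is about $N^2$ times larger than its Euler characteristic. In \S\ref{sec:conf} we cancel the excess one point at a time, keeping track of unfinished cancellations with a Markov chain. The main output is that certain point-pushing operators have negligible kernel on cohomology (Proposition \ref{prop:adm}).

\subsubsection{Extraction of tensor powers}
Let $I$ be the augmentation ideal of $\Q\pi_1(\Sigma,x_0)$. Using these operators, we show that $E$ can be degenerated, with arbitrarily small relative loss, to a module divisible by any given tensor power of $I/I^{s+1}$ (Proposition \ref{prop:extract}).

\subsubsection{Reduction modulo a large prime}
Modulo a prime $p$, a high tensor power of $I/I^{s+1}$ is almost free over a finite quotient of $\Gamma$. For large $p$ and $s$, ranks over that quotient are at least the von Neumann ranks, up to a small error (Lemma \ref{lem:tensor}).

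\subsection{Related work}

\subsubsection{Large $n$ cohomology of moduli spaces}
The top weight cohomology of $\M_{2,n}$ is computed for $n\le11$ in \cite{BCGY}, and Gadish--Hainaut \cite{GH} exhibit factorially large subrepresentations in it. For the compact spaces $\overline{\M}_{g,n}$, Choi--Kiem \cite{CK} prove a Gaussian law for the Betti numbers as $n\to\infty$. There the Betti numbers can be read off from Hodge--Deligne polynomials, which is not possible for the open space. We know of no earlier asymptotic formula for a Betti number of $\M_{g,n}$ near the middle degree with $g\ge2$.

\subsubsection{Representations of mapping class groups}
Moriyama \cite{Mor} and Bianchi--Miller--Wilson \cite{BMW} relate the action on the cohomology of configuration spaces to the Johnson filtration. Dupont--Hain \cite{DH} prove that the action on the sum of the top cohomology groups is faithful. Theorem \ref{thm:rank} can be seen as a quantitative form of faithfulness. The dependence on the number of punctures in Lemma \ref{lem:gr} is known; see Huang--Ramos \cite{HR}.

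\subsubsection{Approximation of $\ell^2$-invariants}
L\"uck's theorem \cite{Luck} approximates $\ell^2$-Betti numbers by finite covers. Fu \cite{Fu} and Guerrero S\'anchez--Souza \cite{GS} replace finite covers by large algebraic representations, for subgroups of products of copies of $\mathrm{SL}_2$. Our Lemma \ref{lem:tensor} is more elementary and gives only one inequality. It combines three known facts: Kazhdan's inequality, the determinant bound used in \cite{Luck}, and the existence of free summands in tensor powers, due to Bryant--Kov\'acs \cite{BK}.

\subsubsection{Queues}
The invariant measure in Lemma \ref{lem:queue} is Kelly's product form for networks of last-in, first-out queues \cite[Chapter 3]{Kelly}. The rule of always moving the walk nearest to its target is familiar from \cite{DTW}.

\section{Cohomology of configuration spaces of punctured surfaces}\label{sec:conf}

All cohomology is rational, and $g\ge5$. Choose distinct points $x_0,x_1,\ldots$ on $\Sigma$. Let $X_m=\Sigma\setminus\{x_0,\ldots,x_m\}$, and let $\Gamma_m$ be the mapping class group fixing each of these points, so that $\Gamma_0=\Gamma$. Put
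\[
E^m_q=H^{N-m-q}(\Conf_{N-m}(X_m)),\qquad e_N=\prod_{i=1}^N(2g+i-2).
\]
We number the moving points $m+1,\ldots,N$ and call $q$ the \emph{codegree}. We have $|\chi(\Conf_N(X_0))|=e_N$ and $|\chi_{g,N+1}|=e_N|\chi_{g,1}|$. The dependence on $N$ is suppressed. Asymptotic statements refer to $N\to\infty$ with all else fixed, and \emph{negligible} means of dimension $o(e_N)$.

Let $V=H_1(\Sigma)$, with symplectic basis $\B$ and dual basis $u^\vee\in\pm\B$, and let $\omega=\sum_{u\in\B}u^\vee\otimes u$. By duality,
\[
H^1(X_m)\cong H_1(\Sigma,\{x_0,\ldots,x_m\})=V\oplus\langle p_1,\ldots,p_m\rangle,
\]
where $p_l$ is a path from $x_0$ to $x_l$. The group $\Gamma_m$ acts on this space through its quotient $J_m=V_\Z^m\rtimes\Sp(V_\Z)$. Pushing $x_l$ around a loop of class $u$ sends $p_l$ to $p_l+u$.

\begin{defn}
A \emph{graded $J_m$-module} is a finite-dimensional $\Z^m$-graded rational representation of $\Sp(V)$, with commuting operators $z_{u,l}$ for $u\in V$ and $1\le l\le m$. We require $z_{u,l}$ to be linear and $\Sp(V)$-equivariant in $u$, and homogeneous of degree the $l$-th unit vector. The push above acts by $\exp z_{u,l}$.

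Fix a three-element set $T_0\subset\B$. A sequence $Y=Y(N)$ of graded $J_m$-modules is \emph{admissible} if $\dim Y=O(e_N)$, and $Y/fY$ is negligible for every nonzero polynomial $f$ in the $z_{u,l}$ with $u\in T_0$.
\end{defn}

Admissibility is preserved by quotients, finite direct sums, and tensor products with a fixed rational representation of $\Sp(V)$.

\subsection{A basis for the Totaro complex}

By Totaro \cite{Tot}, the Leray spectral sequence of $\Conf_{N-m}(X_m)\subset X_m^{N-m}$ has the following second page $A^m$. It is generated over $H^*(X_m^{N-m})$ by classes $G_{ji}$ of degree one. These satisfy the Arnold relations, and multiplication by $G_{ji}$ identifies the classes pulled back from factors $j$ and $i$. The differential $\partial$ sends $G_{ji}$ to the diagonal class, which is $\omega$ placed in those two factors, up to a global sign.

A basis of $A^m$ is obtained by choosing for each point $i$ one of the symbols
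\[
\psi,\qquad u\in\B,\qquad p_l\quad(1\le l<i).
\]
Here $\psi$ stands for $1\in H^0(X_m)$, the symbols $u$ and $p_l$ with $l\le m$ stand for classes in $H^1(X_m)$, and $p_l$ with $l>m$ stands for $G_{li}$. Let $D_i$ be the span of these $2g+i$ symbols, so that $A^m=D_{m+1}\otimes\cdots\otimes D_N$. The codegree is the number of symbols $\psi$.

The edges $G_{li}$ form a forest, in which the root of each tree is its least vertex. Since $H^2(X_m)=0$, the differential acts only on trees whose root carries $\psi$. It cuts an edge, and places $\omega$ on the roots of the two resulting trees.

\begin{exmp}\label{ex}
For $m=0$ and $N=3$, the element $(\psi,p_1,p_2)$ is $G_{12}G_{23}$. Its differential is $\sum_u(u^\vee,u,p_2)\pm\sum_u(u^\vee,p_1,u)$.
\end{exmp}

Let $y_{u,l}$ be the operator on $D_i$ that sends $p_l$ to $u$ and kills the other symbols. Then $A^m$ is a complex of graded $J_m$-modules, where $z_{u,l}$ is the sum of the $y_{u,l}$ over all factors and the $l$-th degree is minus the number of symbols $p_l$. Let $Y^m_q$ be its cohomology in codegree $q$. Write $P^m_n(t)=\sum_qt^q\dim H^{n-q}(\Conf_n(X_m))$.

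\begin{lem}\label{lem:gr}
The $\Gamma_m$-module $Y^m_q$ is an associated graded of $E^m_q$. Moreover,
\begin{equation}\label{eq:gysin}
P^{m+1}_n=P^m_n+nP^{m+1}_{n-1}.
\end{equation}
\end{lem}

\begin{proof}
The complement of $\Conf_n(X_{m+1})$ in $\Conf_n(X_m)$ is a smooth divisor, consisting of $n$ copies of $\Conf_{n-1}(X_{m+1})$. There is an embedding $X_m\to X_{m+1}$ whose composite with the inclusion is isotopic to the identity. So restriction is injective on cohomology, and the Gysin sequence gives \eqref{eq:gysin}. Consequently $\sum_nP^m_nx^n/n!=(1-x)^{-m}\sum_nP^0_nx^n/n!$.

The same identity holds for the cohomology of the complexes $A^m$. Indeed, $\partial$ does not affect trees whose root carries some $p_l$ with $l\le m$, and there are $m(m+1)\cdots(m+j-1)$ forests of such trees on $j$ points. It therefore suffices to prove that the spectral sequence degenerates after $\partial$ when $m=0$. In that case $H^*(X_0)$ is pure, so the term of bidegree $(i,j)$ has weight $i+2j$. All later differentials vanish for weight reasons, as in \cite{Tot}.
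\end{proof}

\subsection{Cancelling one point at a time}

Set $t_g=(2g-5)/\zeta(2)-3$. Then $t_5>0$ and $t_6>1$.

\begin{prop}\label{prop:adm}
Let $0<t<t_g$ and $m\ge0$.
\begin{enumerate}
\item We have $\sum_qt^q\dim Y^m_q=O(e_N)$.
\item Each $Y^m_q$ is admissible.
\item We have $\limsup_{g\to\infty}\limsup_{N\to\infty}P^0_N(2)/e_N\le e^3$.
\end{enumerate}
\end{prop}

We first simplify the differential. Give a basis element the weight
\[
\sum_{\text{edges }G_{ji}}j\ -\sum_{\text{points }r\text{ carrying }\psi}r.
\]
Cutting the edge $G_{ji}$ in a tree with root $r$ changes the weight by $r-j\le0$, and the operators $z_{u,l}$ with $l\le m$ preserve it. In the associated graded complex, only edges at a root are cut. In Example \ref{ex}, the second sum disappears.

This graded complex is $C^m$, defined by descending induction as follows. Let $R_a=\Q[z_{u,l}:u\in\B,\ l\le a]$. Let $C^N=\Q$, with all variables acting by zero. Let $C^a=D_{a+1}\otimes C^{a+1}$, where $z_{u,l}\in R_a$ acts by $y_{u,l}\otimes1+1\otimes z_{u,l}$. Its differential is that of $C^{a+1}$, with the Koszul sign, plus
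\[
\psi\otimes v\longmapsto\sum_{u\in\B}u^\vee\otimes z_{u,a+1}v.
\]

For a bounded complex $F$ of finitely generated free $R_a$-modules, graded by codegree, let $\Phi_a(F)$ be the Poincar\'e polynomial of $F\otimes_{R_a}C^a$, evaluated at $t>0$. Passing to an associated graded can only enlarge homology, so
\begin{equation}\label{eq:start}
\sum_qt^q\dim Y^m_q\le\Phi_m(R_m),\qquad
\sum_qt^q\dim(Y^m_q/fY^m_q)\le\Phi_m(\cone f)
\end{equation}
for $f\in R_m$. Moreover $\Phi_a(F)=\Phi_{a+1}(F')$, where $F'=F\otimes_{R_a}(D_{a+1}\otimes R_{a+1})$ is formed using the action and differential just given.

Fix $d\ge3$. A \emph{job} consists of an index $l$, an ordered set $T$ of $d$ \emph{labels} in $\B$, and a vector $k\in\Z_{>0}^T$. Its complex, in codegrees $1$ and $0$, is
\[
F(k)=\bigl[\,R_a\longrightarrow R_a^T\,\bigr],\qquad 1\longmapsto(z_{u,l}^{k_u})_{u\in T}.
\]
Its \emph{request} is the first $u\in T$ for which $k_u$ is minimal. If some $k_u$ becomes zero, the complex is homotopy equivalent to $R_a^{d-1}$, and we say that the job \emph{leaves}.

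\begin{lem}\label{lem:step}
Let $F$ be a tensor product of jobs with distinct indices. Choose an ordering $u_1,\ldots,u_{2g}$ of $\B$ and some jobs to be \emph{served}. Assume that the served jobs have distinct requests, none among $u_1,\ldots,u_d$, and that each request precedes the other labels of its job in this ordering. Then $F'$ has a filtration whose graded pieces are:
\begin{enumerate}
\item $F$ tensored with a new job having index $a+1$, labels $\pm u_1^\vee,\ldots,\pm u_d^\vee$, and $k=(1,\ldots,1)$;
\item for each served job with request $u$, the sum of the two complexes obtained from $F$ by changing its $k_u$ to $k_u+1$ and to $k_u-1$;
\item a copy of $F$ for each remaining symbol of $D_{a+1}$.
\end{enumerate}
Here scalars are extended to $R_{a+1}$.
\end{lem}

\begin{proof}
Partition the symbols of $D_{a+1}$ into the following ordered list of groups. First come the $p_l$ that do not belong to a served job, one by one. Next comes $\{\psi,u_1,\ldots,u_d\}$. Finally, for $j=d+1,\ldots,2g$, comes $\{p_l,u_j\}$ if the job with index $l$ is served with request $u_j$, and $\{u_j\}$ otherwise.

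The differential of $F'$ can change the symbol only from $\psi$ to an element of $\B$, or from $p_l$ to a label of job $l$. By our assumptions it never moves to an earlier group. This gives the filtration, and the pieces (1) and (3).

On the piece for $\{p_l,u\}$, the complex of job $l$ is tensored with $\Q^2$, and $z=z_{u,l}$ is replaced by $z+y$, where $y^2=0\ne y$. The matrix $(z+y)^{k_u}$ has Smith normal form $\operatorname{diag}(z^{k_u-1},z^{k_u+1})$ over $\Q[z]$. The other components of the job's differential are scalar matrices, so they stay unchanged if we make the same change of basis in their targets as in the source. This gives (2).
\end{proof}

Think of serving a job as moving its requested coordinate by $\pm1$ with equal probability. Let $\tau_d$ be the expected number of services before a new job leaves. A simple random walk started at $k$ hits $\{0,k+1\}$ after $k$ steps on average, and hits $k+1$ first with probability $k/(k+1)$. So a job reaches $(k,\ldots,k)$ with probability $k^{-d}$, and
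\begin{equation}\label{eq:tau}
\tau_d=\sum_{k\ge1}k^{1-d}\sum_{j=0}^{d-1}\Bigl(\frac k{k+1}\Bigr)^j,
\qquad \tau_3=2\zeta(2),\qquad\lim_{d\to\infty}\tau_d=2.
\end{equation}

We choose which jobs to serve as follows. Jobs wait in stacks at $\sigma$ \emph{stations}. At each step $\kappa$ randomly chosen stations are open, and the top job at each open station is served. A new job, or a job that has just been served, goes on top of the stack at its station. We use two schemes.

\emph{Scheme I.} Take $d=3$. There is one station for each three-element subset of $\B$ with a distinguished element, and a job waits at the station given by its labels and its request. Choose the ordering of $\B$ uniformly at random, and open the stations $(\{u_j,u_{j+1},u_{j+2}\},u_j)$ for $4\le j\le2g-2$. Thus $\kappa=2g-5$.

\emph{Scheme II.} Take $3\le d\le g$. Choose $\sigma=2\lfloor g/d\rfloor$ disjoint $d$-element subsets of $\B$, permuted by duality. These are the stations, and a job waits at its set of labels. Choose one of them uniformly to be $\{u_1,\ldots,u_d\}$, and open the other $\kappa=\sigma-1$. Continue the ordering with the requests of the served jobs, followed by the rest of $\B$.

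Both schemes satisfy the hypotheses of Lemma \ref{lem:step}. In both, every station is open with probability $\kappa/\sigma$ and receives the same average amount of work.

A \emph{state} $x$ is the collection of stacks, with indices forgotten, and $|x|$ is its number of jobs. Let $\mathcal Q$ be the Markov generator in which new jobs arrive at total rate $d-1$, and the top job of each stack moves up, and moves down, at rate $\kappa/\sigma$ each. Put
\[
\theta=\frac{d+t}{d-1},\qquad\rho_t=\frac{(d+t)\tau_d}{2\kappa}.
\]

\begin{lem}\label{lem:queue}
There is a measure $\mu$, positive on all states reachable from the empty state, with $\mu\mathcal Q=0$ and $\sum_x\mu(x)\theta^{|x|}=(1-\rho_t)^{-\sigma}$ whenever $\rho_t<1$. This includes the case $t=-1$, $\theta=1$.
\end{lem}

\begin{proof}
For a job type $\alpha=(T,k)$, let $\lambda(\alpha)$ be $d-1$ times the expected number of visits of a random new job to $\alpha$. Let $\beta=2\kappa/\sigma$, and let $\mu(x)$ be the product of $\lambda(\alpha)/\beta$ over the jobs $\alpha$ in $x$.

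The flow out of $x$ is $\mu(x)(d-1)$, plus $\mu(x)\beta$ for each nonempty stack. Since every job eventually leaves, the flow into $x$ caused by a job leaving is $\mu(x)(d-1)$. Now consider a nonempty stack with top job $\alpha$, and let $x'$ be $x$ with that job removed. The flow into $x$ caused by an arrival or a service that produces this job is $\mu(x')\lambda(\alpha)=\mu(x)\beta$. Hence $\mu\mathcal Q=0$.

Finally, the sum of $\lambda(\alpha)/\beta$ over the types at one station is $(d-1)\tau_d/2\kappa=\rho_{-1}$, and $\theta\rho_{-1}=\rho_t$. Sum a geometric series for each station.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:adm}]
Divide $\Phi_a(F)$ by $(d-1)^{|x|}$, where $x$ is the state of $F$. With this normalization, piece (1) of Lemma \ref{lem:step} has weight $d-1$, and each summand in (2) or (3) has weight $1$, also when a job leaves. At point $i$ the weights add up to $w_i=2g+i-2$. Average over the random choices of the scheme, and iterate. At the end all variables act by zero, so each remaining job contributes $\theta$. We obtain
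\begin{equation}\label{eq:markov}
\Phi_m(R_m)\le\frac{e_N}{e_m}\,\mathbb E\bigl[\theta^{|x(N)|}\bigr],
\end{equation}
where $x(m)$ is empty and the $i$-th step has transition matrix $1+\mathcal Q/w_i$.

Assume $\rho_t<1$. The total jump rate is at most $d-1+2\kappa<4g-1$. For $i>2g$, the $i$-th step therefore consists in making one step of the fixed chain $\mathsf P=1+\mathcal Q/(4g-1)$ with probability $(4g-1)/w_i$. At time $\max(m,2g)$ the law of $x$ has finite support, so it is at most $C\mu$ for some $C$. By invariance this bound persists at all later times. Hence the variables $\theta^{|x(N)|}$ are uniformly integrable.

The chain $\mathsf P$ is aperiodic, every state leads to the empty state, and $\mu$ is finite. So it is irreducible and positive recurrent on the support of $\mu$. Since $\sum1/w_i=\infty$, the number of steps of $\mathsf P$ tends to infinity almost surely. Therefore
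\begin{equation}\label{eq:limit}
\mathbb E\bigl[\theta^{|x(N)|}\bigr]\longrightarrow\Bigl(\frac{1-\rho_{-1}}{1-\rho_t}\Bigr)^{\sigma}.
\end{equation}
In Scheme I, the condition $\rho_t<1$ says exactly that $t<t_g$, which proves (1). In Scheme II, the right side of \eqref{eq:limit} tends to $\exp((1+t)\tau_d/2)$ as $g\to\infty$. Taking $t=2$ and then $d\to\infty$ proves (3).

For (2), use Scheme I and start from $\cone f$, which we carry along as an extra tensor factor. Fix $\ell\ge1$. We serve this factor $\ell$ times with each of the variables $z_{u,l}$, for $u\in T_0$ and $l\le m$, in turn. We do so only when the station $(T_0,u)$ is open and empty. The proof of Lemma \ref{lem:step} applies, with $\{p_l,u\}$ as one of the groups. Each service tensors the factor with $\Q^2$ and replaces $z_{u,l}$ by $z_{u,l}+y$. We normalize by the rank of the factor. The law of $x$ is unchanged, and by recurrence the services are completed with probability tending to $1$.

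Once they are complete, the factor is $\cone f(z+y)$. Here each variable has its own nilpotent operator $y$, acting on its own copy of $(\Q^2)^{\otimes\ell}$. Let $f_0$ be the lexicographically leading monomial of $f$. Filtering lexicographically by the degrees in these copies leaves a nonzero constant multiple of $f_0(y)$. Each $y$ has $\binom\ell{\lfloor\ell/2\rfloor}\le2^\ell/\sqrt\ell$ Jordan blocks. So the kernel and cokernel of $f_0(y)$ have relative dimension at most $(\deg f)/\sqrt\ell$.

Thus the extra factor multiplies the integrand in \eqref{eq:markov} by at most $(1+t)(\deg f)/\sqrt\ell$ if its services are complete, and by at most $1+t$ otherwise. Uniform integrability gives $\limsup\Phi_m(\cone f)/e_N=O(1/\sqrt\ell)$. Let $\ell\to\infty$ and apply \eqref{eq:start}.
\end{proof}

\subsection{The limiting constants}

\begin{cor}\label{cor:constants}
The limits $c_{g,q}=\lim_N\dim E^0_q/e_N$ exist, and $c_{g,q}\ge1/q!$. As $g\to\infty$, we have $c_{g,q}\to e/q!$ and $\sum_qc_{g,q}\to e^2$.
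\end{cor}

\begin{proof}
Let $a_n$ and $b_n$ be the coefficients of $t^q$ in $P^1_n$ and $P^0_n$. The Leray spectral sequence of $\Conf_N(X_0)\to X_0$ gives
\[
b_N=(2g-1)a_{N-1}+\dim H^0(X_0;E^1_q)+\dim H^0(X_0;E^1_{q-1}).
\]
The last two terms are bounded by the kernels of $z_{u,1}$, for $u\in T_0$, on $Y^1_q$ and $Y^1_{q-1}$. So they are $o(e_N)$. By \eqref{eq:gysin} we also get $a_N\ge(2g+N-1)a_{N-1}$, which says that $a_N/e_{N+1}$ is nondecreasing. It is bounded by Proposition \ref{prop:adm}(1). Hence $b_N/e_N$ converges, and $a_0=1$ for $q=0$ gives $c_{g,0}\ge1$.

The differential of $A^0$ neither creates nor destroys an isolated point carrying $\psi$. So $P^0_N=\sum_j\binom Njt^j\bar P_{N-j}$, where the $\bar P_n$ have nonnegative coefficients. We have $\binom Nje_{N-j}/e_N\to1/j!$. It follows that
\[
\sum_qc_{g,q}t^q=e^t\,\bar C_g(t)
\]
for a series $\bar C_g$ with nonnegative coefficients. In particular $c_{g,q}\ge c_{g,0}/q!$.

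For $g\ge6$ we have $t_g>1$, so we may pass to the limit in $P^0_N(-1)=e_N$. This gives $\bar C_g(1)\ge\bar C_g(-1)=e$. Proposition \ref{prop:adm}(3) gives $\bar C_g(2)\le e+o(1)$ as $g\to\infty$. So the constant term of $\bar C_g$ tends to $e$, and the sum of its other coefficients tends to $0$.
\end{proof}

\section{From configuration space to moduli space}

\subsection{Degenerations of representations}

Let $A$ and $A'$ be finite-dimensional representations of a group $G$. We write $A\dg_\eta A'$ if $A'$ is reached from $A$ by finitely many of the following moves, with total cost at most $\eta$.
\begin{itemize}
\item Pass to the associated graded of a filtration by submodules. This costs nothing.
\item Pass to a submodule or a quotient, or do the reverse. This costs the absolute value of the change in dimension.
\end{itemize}

\begin{lem}\label{lem:moves}
\begin{enumerate}
\item If $A\dg_\eta A'$ and $B$ is a matrix over $\Q G$, then $\rk(B\,|\,A)\ge\rk(B\,|\,A')-C_B\eta$.
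\item Let $P$ be a sum of terms of total degree $k$ on some page of a first quadrant spectral sequence of finite-dimensional $G$-modules. Suppose that the other terms of degree $k$, together with the terms that can exchange a differential with $P$, have total dimension at most $\eta$. Then the abutment satisfies $H^k\dg_\eta P$.
\item Let $K$ be a normal subgroup of $G$ with a finite classifying complex of dimension $k$, and put $h(A)=\sum_{j<k}\dim H^j(K;A)$. If $A\dg_\eta A'$, then
\[
h(A)\le h(A')+C_K\eta\qquad\text{and}\qquad H^k(K;A)\dg_{C_K(\eta+h(A'))}H^k(K;A').
\]
\end{enumerate}
The constants depend only on $B$ and on $K$, respectively.
\end{lem}

\begin{proof}
The rank of a block triangular matrix is at least the sum of the ranks of its diagonal blocks, which gives (1). Part (2) is immediate.

For (3), a move of the first kind does not decrease $h$. Since $H^k(K;-)$ is right exact, an associated graded of $H^k(K;A)$ is a quotient of $H^k(K;\gr A)$. So the induced cost is the increase in $\dim H^k$. A move of the second kind with cost $\eta_0$ changes $h$ by $O(\eta_0)$, and induces a map on $H^k$ with kernel and cokernel of dimension $O(\eta_0)$. The total cost is thus at most $\dim H^k(K;A')-\dim H^k(K;A)+O(\eta)$. Comparing Euler characteristics bounds this by $O(\eta+h(A'))$.
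\end{proof}

\subsection{Truncated path modules}

Let $\pi=\pi_1(\Sigma,x_0)$, with augmentation ideal $I\subset\Q\pi$, and let $U_s=I^s/I^{s+1}$. By Labute \cite{Lab}, the algebra $U=\bigoplus_sU_s$ is $T(V)/(\omega)$. The same presentation holds over $\Z$, and is torsion-free. Being an enveloping algebra, $U$ is a domain, also after extension of the ground field.

Fix $s\ge1$. Let $\pi(x_0,x)$ be the set of homotopy classes of paths from $x_0$ to $x$, and let $Z^s$ be the local system on $\Sigma$ with fiber $\Q\pi(x_0,x)/I^s\pi(x_0,x)$. Its fiber $Z^s_l$ at $x_l$ is a $\Gamma_m$-module for $l\le m$. Put
\[
\mathbf I=\ker\Bigl(\bigoplus_{l=0}^m\Q\pi(x_0,x_l)\to\Q\Bigr),\qquad W=W^s_m=\mathbf I/I^s\mathbf I.
\]
As a left $\Q\pi$-module, $\mathbf I$ is the direct sum of $I$ and a free module on the elements $p_l-1$. So $W\supset I/I^{s+1}\supset U_s$, and $W^s_0=I/I^{s+1}$. Both $Z^s_l$ and $W$ have filtrations on whose graded pieces $\Gamma_m$ acts through rational representations of $\Sp(V)$.

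\begin{lem}\label{lem:paths}
We have $H^0(X_m;Z^s)=U_{s-1}$ and $H^1(X_m;Z^s)=W$. Cup product with the class dual to $\xi\in V$ is $a\mapsto\pm a\xi\in U_s$. For $1\le l\le m$, the $\Gamma_m$-module $Z^{s+1}_l$ embeds in $W$.
\end{lem}

\begin{proof}
The invariants of $\pi$ in $\Q\pi/I^s$ are $U_{s-1}$, because $U$ is a domain. Let $\mathbf x=\{x_0,\ldots,x_m\}$, with preimage $\tilde{\mathbf x}$ in the universal cover $\tilde\Sigma$. Duality and right exactness give
\[
H^1(X_m;Z^s)=H_1(\Sigma,\mathbf x;Z^s)=\Q\pi/I^s\otimes_{\pi}H_1(\tilde\Sigma,\tilde{\mathbf x}),
\]
and $H_1(\tilde\Sigma,\tilde{\mathbf x})=\widetilde H_0(\tilde{\mathbf x})=\mathbf I$. A loop $\gamma$ with constant coefficient $a\in U_{s-1}$ corresponds to $a(\gamma-1)$, which gives the cup product.

Finally, send a path from $x_0$ to $x_l$ to that path minus the constant path. This is equivariant. For $\lambda\in\Q\pi$ with augmentation $\varepsilon(\lambda)$, it sends $\lambda p_l$ to $\lambda(p_l-1)+(\lambda-\varepsilon(\lambda))$. This lies in $I^s\mathbf I$ exactly when $\lambda\in I^{s+1}$.
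\end{proof}

For a nonzero vector $\xi$, possibly defined over an extension field, put $W_\xi=W/U_{s-1}\xi$.

\begin{lem}\label{lem:iota}
If $\xi,\xi',\xi''$ are linearly independent, then the map
\[
\iota\colon W\to W_\xi\otimes W_{\xi'}\otimes W_{\xi''},\qquad
w\mapsto\bigl(w\otimes(\xi'')^s+(\xi'')^s\otimes w\bigr)\otimes\xi^s
\]
is injective.
\end{lem}

\begin{proof}
The homomorphism $U\to\operatorname{Sym}V$ shows that $\xi^s\notin U\xi''$ and $(\xi'')^s\notin U\xi+U\xi'$. If $\iota(w)=0$, there is therefore a scalar $\lambda$ with $w=\lambda(\xi'')^s$ in $W_\xi$ and $w=-\lambda(\xi'')^s$ in $W_{\xi'}$. Subtracting gives $\lambda=0$. So $w=a\xi=a'\xi'$ with $a,a'\in U_{s-1}$.

By the presentation of $U$, we have $a\otimes\xi-a'\otimes\xi'=\sum_ubu^\vee\otimes u$ for some $b\in U_{s-2}$. Apply to the second factor a nonzero functional that vanishes on $\xi$ and $\xi'$. This gives $bv=0$ for a nonzero $v\in V$. Hence $b=0$, and so $a=0$.
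\end{proof}

\subsection{Extracting tensor factors}

\begin{prop}\label{prop:extract}
Let $s\ge1$, $m\ge0$, $q\ge0$ and $\epsilon>0$. Let $L=L_1\otimes\cdots\otimes L_r$, where the $L_j$ are nonzero submodules of $W^s_m$. There is an admissible sequence $Y$ such that $E^m_q\dg_{\epsilon e_N}L\otimes Y$ for all large $N$.
\end{prop}

The proof is an induction on $s$, whose step is the following lemma. For $\nu\ge1$, let $M=m+\nu$ and $K=\pi_1\Conf_\nu(X_m)$. Then $K$ has a finite classifying complex of dimension $\nu$, and $\Gamma_M/K=\Gamma_m$. Define $h$ as in Lemma \ref{lem:moves}(3).

\begin{lem}\label{lem:key}
Fix $s$, $m$ and $L$ as above. There are numbers $\epsilon_\nu\to0$ with the following property. Let $Y$ be an admissible sequence of graded $J_M$-modules, and let
\[
A=Z^s_{m+1}\otimes\cdots\otimes Z^s_M\otimes Y.
\]
Then $h(A)=o(e_N)$, and there is an admissible sequence $Y'$ of graded $J_m$-modules with $H^\nu(K;A)\dg_\eta L\otimes Y'$, where $\eta\le\epsilon_\nu\dim H^\nu(K;A)+o(e_N)$.
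\end{lem}

\begin{proof}
Write $X=X_m$. The local system $A$ is defined on the fiber power of the universal curve, so it extends across the diagonals of $X^\nu$. All spectral sequences below exist in families over $\M_{g,m+1}$, and hence are $\Gamma_m$-equivariant.

\emph{Step 1: reduction to powers of $X$.}
As in \cite{Tot}, the Leray spectral sequence of $\Conf_\nu(X)\subset X^\nu$ has second page
\[
\bigoplus_PH^{*-(\nu-|P|)}(X^P;A)^{\oplus a_P},\qquad a_P=\prod_{\beta\in P}(|\beta|-1)!.
\]
Here $P$ runs over the partitions of $\{m+1,\ldots,M\}$, and $X^P$ is the corresponding diagonal. We will show that if $P$ has $k$ blocks, then $H^j(X^P;A)$ is negligible for $j<k$. We will also show that $H^k(X^P;A)$ degenerates to a module of the required form, at cost $\delta_k\dim H^k(X^P;A)+o(e_N)$, where $\delta_k\le1$ and $\delta_k\to0$.

This suffices, by Lemma \ref{lem:moves}(2). Indeed, the summand for $P$ then has dimension $a_P(2g-1+m)^{|P|}\dim A+o(e_N)$. We have $\sum_Pa_Px^{|P|}=x(x+1)\cdots(x+\nu-1)$. So under these weights $|P|$ is a sum of independent Bernoulli variables, whose mean tends to infinity with $\nu$. Take $\epsilon_\nu$ to be the expectation of $\delta_{|P|}$.

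\emph{Step 2: a complex over a polynomial ring.}
Fix $P$. Keep one factor $Z^s_l$ in each block. Replace the others by their associated gradeds for the $I$-adic filtration, and absorb these into $Y$, which remains admissible. Then filter $Y$ by the sum of its last $\nu$ degrees. The graded pieces are constant on $X^P$. The monodromy of $Y$ along a loop of class $u$ in the factor $\beta$ is $\exp z_{u,\beta}$, where $z_{u,\beta}=\sum_{l\in\beta}z_{u,l}$.

Let $S=\Q[z_{u,\beta}]$ and $\xi_\beta=\sum_uu^\vee\otimes z_{u,\beta}\in V\otimes S$. Thus $S$ is the coordinate ring of the space of $k$-tuples of vectors $\xi_\beta$. The first differential of the resulting spectral sequence is cup product with the classes dual to the $\xi_\beta$. By Lemma \ref{lem:paths} and the K\"unneth formula, its first page is $\mathcal C\otimes_SY$, where up to signs
\[
\mathcal C=\bigotimes_{\beta\in P}\bigl[\,U_{s-1}\otimes S\xrightarrow{\ \cdot\,\xi_\beta\ }W\otimes S\,\bigr].
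\]
By Lemma \ref{lem:moves}(2), it is enough to prove the claims of Step 1 for the cohomology of this complex.

Divide the blocks into triples, with at most two left over. Let $f$ be the product of the determinants $\det(z_{u,\beta})$, where $u\in T_0$ and $\beta$ runs over a triple, and of one variable $z_{u,\beta}$ with $u\in T_0$ for each leftover block. Then $Y/fY$ is negligible. Where $f\ne0$, every $\xi_\beta$ is nonzero, and the three vectors in each triple are independent.

\emph{Step 3: inverting $f$ has negligible effect.}
As a module over the principal ideal domain $\Q[f]$, the space $Y$ has $o(e_N)$ generators, since $Y/fY$ is negligible and the $z_{u,l}$ are nilpotent. (The polynomial $f$ is homogeneous of positive degree.) The same is true of any subquotient of $Y^{\oplus a}$, for fixed $a$. Such a subquotient is therefore negligible if it is killed by a fixed power of $f$.

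Now suppose that a bounded complex of finitely generated free $S$-modules becomes, after inverting $f$, a resolution of a projective module of rank $\varrho$. Then a fixed power of $f$ is null-homotopic below the top degree. After tensoring with $Y$, the cohomology below the top degree is negligible. By the Euler characteristic, the top cohomology has dimension $\varrho\dim Y+o(e_N)$. Applied to a finite free resolution, this shows that
\begin{equation}\label{eq:dim}
\dim(\mathcal G\otimes_SY)=\varrho\dim Y+o(e_N)
\end{equation}
for every finitely generated $S$-module $\mathcal G$ such that $\mathcal G[1/f]$ is projective of rank $\varrho$.

Since $U$ is a domain, each map $\cdot\,\xi_\beta$ is injective at every point where $f\ne0$. Its cokernel $\mathcal W_\beta$ is therefore projective there, of rank $\varrho_0=\dim W-\dim U_{s-1}$. So $\mathcal C\otimes_SY$ has negligible cohomology below degree $k$, and its top cohomology is $(\bigotimes_\beta\mathcal W_\beta)\otimes_SY$.

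\emph{Step 4: finding the factors $L_j$.}
Distribute the triples as evenly as possible among the indices $j=1,\ldots,r$. For a triple assigned to $j$, the formula of Lemma \ref{lem:iota} defines a map
\[
L_j\otimes S\longrightarrow\mathcal W_\beta\otimes_S\mathcal W_{\beta'}\otimes_S\mathcal W_{\beta''}.
\]
It is $\Gamma_m$-equivariant, because the elements $\xi_\beta^s\in U_s\otimes S$ are invariant. It is injective at every point where $f\ne0$, so it is a split injection after inverting $f$. Tensor it with the factors belonging to the other blocks and with $Y$. By \eqref{eq:dim}, the resulting map has negligible kernel.

Doing this for each triple in turn, we degenerate the top cohomology at cost $o(e_N)$ to a direct sum. In each summand, each triple contributes either $L_j\otimes S$ or the cokernel of the map above. Discard the summands in which some index $j$ never contributes $L_j\otimes S$. By \eqref{eq:dim}, and up to $o(e_N)$, these make up a proportion at most
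\[
\delta_k=\min\bigl\{1,\ r(1-\varrho_0^{-3})^{\lfloor k/3r\rfloor}\bigr\}.
\]

Each remaining summand has the form $L\otimes(\mathcal G\otimes_SY)$. Here $\mathcal G\otimes_SY$ is a quotient of $D\otimes Y$, where $D$ is a tensor product of submodules of $W$. The kernel of this quotient is stable under $\Gamma_m$ and under the operators $1\otimes z_{u,l}$ with $l\le m$. It is also homogeneous for the first $m$ gradings of $Y$. Filter $D$ so that $\Gamma_m$ acts on $\gr D$ through a rational representation of $\Sp(V)$. Since $\Sp(V_\Z)$ is Zariski dense, the associated graded of $\mathcal G\otimes_SY$ is a quotient of the graded $J_m$-module $\gr D\otimes Y$. It is therefore admissible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:extract}]
Choose $\nu$ large, and let $M=m+\nu$. We claim that for every $q'\ge0$ and $\epsilon'>0$ there is an admissible $Y$ with
\begin{equation}\label{eq:input}
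E^M_{q'}\dg_{\epsilon'e_N}A=Z^s_{m+1}\otimes\cdots\otimes Z^s_M\otimes Y
\end{equation}
for all large $N$. If $s=1$, the modules $Z^1_l$ are trivial, and this is Lemma \ref{lem:gr} together with Proposition \ref{prop:adm}. If $s>1$, it is the case $s-1$ of the proposition, because $Z^s_l$ embeds in $W^{s-1}_M$.

As $\epsilon'$ is arbitrary, Lemmas \ref{lem:key} and \ref{lem:moves}(3) give $h(E^M_{q'})=o(e_N)$ for each $q'$. The Leray spectral sequence of $\Conf_{N-m}(X_m)\to\Conf_\nu(X_m)$ then gives $E^m_q\dg_{o(e_N)}H^\nu(K;E^M_q)$. Apply Lemma \ref{lem:moves}(3) to \eqref{eq:input} with $q'=q$, and then Lemma \ref{lem:key}. We get
\[
E^m_q\dg H^\nu(K;A)\dg L\otimes Y'.
\]
The first arrow costs at most $C_K\epsilon'e_N+o(e_N)$. The second costs at most $\epsilon_\nu(\dim E^m_q+C_K\epsilon'e_N)+o(e_N)$. Since $\dim E^m_q=O(e_N)$, it remains to choose first $\nu$ large and then $\epsilon'$ small.
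\end{proof}

\subsection{Tensor powers modulo a prime}

\begin{lem}\label{lem:tensor}
Let $B$ be a matrix over $\Q\Gamma$ and let $\epsilon>0$. There are $s$ and $r$ such that, with $W=I/I^{s+1}$, every rational representation $Y$ of $\Sp(V)$ satisfies
\[
\rk(B\,|\,W^{\otimes r}\otimes Y)\ge(\rk^{(2)}B-\epsilon)\dim(W^{\otimes r}\otimes Y).
\]
\end{lem}

\begin{proof}
Clear denominators, so that $B$ is a matrix over $\Z\Gamma$. Let $Q$ be a finite quotient of $\Gamma$. If $\Gamma\to Q$ is injective on a large enough finite set, then
\[
\rk(B\,|\,\Q Q)\ge(\rk^{(2)}B-\epsilon/3)|Q|.
\]
This is Kazhdan's inequality; see \cite{Luck}. Indeed, the normalized spectral measures of $B^*B$ on such quotients have uniformly bounded support, and their moments converge to those on $\ell^2\Gamma$. The mass at $0$ is upper semicontinuous.

By Hadamard's inequality, every minor of $B$ acting on $\Z Q$ has absolute value at most $C^{|Q|}$, where $C$ depends only on $B$. If the rank drops by $j$ modulo $p$, then $p^j$ divides each nonzero minor of maximal size. So for all large $p$, independently of $Q$,
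\begin{equation}\label{eq:modp}
\rk(B\,|\,\F_pQ)\ge(\rk^{(2)}B-2\epsilon/3)|Q|.
\end{equation}

The group $\Gamma$ embeds in $\operatorname{Aut}\pi$, and $\bigcap_sI^s=0$ because $\pi$ is residually torsion-free nilpotent. Let $\overline W$ be the reduction modulo $p$ of the natural lattice in $W$, with scalars extended to $\overline{\F}_p$. Let $Q$ be the image of $\Gamma$ in $\GL(\overline W)$. We can choose $s\ge2$, and then $p$, so that \eqref{eq:modp} holds for this $Q$.

No nontrivial element of $Q$ is a scalar, since an element acting on $U_1$ by $\lambda$ acts on $U_2$ by $\lambda^2$. So some $v\in\overline W$ has pairwise nonproportional translates under $Q$. The translates of $v^{\otimes|Q|}$ are then linearly independent. Hence $\overline W^{\otimes|Q|}$ has a nonzero free submodule, which is a direct summand. The tensor product of a free module with any module is free. So the proportion of $\overline W^{\otimes r}$ occupied by a free summand tends to $1$ as $r\to\infty$.

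Finally, $Y$ embeds in a sum of tensor powers of $V$. It therefore has an invariant lattice whose reduction $\overline Y$ embeds in a sum of tensor powers of $V_\Z/p$. Thus $\overline Y$ is a $Q$-module, and $\overline W^{\otimes r}\otimes\overline Y$ has a free summand of at least the same proportion. Reduction modulo $p$ does not increase ranks, so \eqref{eq:modp} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Choose $s$ and $r$ by Lemma \ref{lem:tensor}. Apply Proposition \ref{prop:extract} with $m=0$ and $L=W^{\otimes r}$, and then Lemma \ref{lem:moves}(1). The error is an arbitrarily small multiple of $e_N$, and $\dim E\sim c_{g,q}e_N$ with $c_{g,q}>0$.
\end{proof}

\subsection{The Betti numbers of $\M_{g,n}$}

We use two facts about $\Gamma$. First, it has a finite index subgroup with a finite classifying space \cite{Harer}. So $\Q$ has a finite resolution $\mathcal P_*$ by finitely generated projective $\Q\Gamma$-modules. Second, its $\ell^2$-Betti numbers vanish outside degree $3g-2$, where the value is $|\chi_{g,1}|$. This follows from the theorems of Gromov \cite{Gro} and McMullen \cite{McM} on K\"ahler hyperbolicity; see \cite[Appendix D]{Kida}.

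\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $q$ and let $E=E^0_q$. Each $\mathcal P_j$ is the image of an idempotent matrix over $\Q\Gamma$. Applying Theorem \ref{thm:rank} to this idempotent and to its complement gives
\[
\dim\operatorname{Hom}_\Gamma(\mathcal P_j,E)=(\dim^{(2)}\mathcal P_j+o(1))\dim E.
\]
In particular, the Euler characteristic of $H^*(\Gamma;E)$ is $(\chi_{g,1}+o(1))\dim E$. Applying Theorem \ref{thm:rank} to the differentials gives
\[
\dim H^j(\Gamma;E)\le(b^{(2)}_j(\Gamma)+o(1))\dim E.
\]
So $H^j(\Gamma;E)$ is negligible for $j\ne3g-2$. By the Euler characteristic and Corollary \ref{cor:constants},
\[
\dim H^{3g-2}(\Gamma;E^0_q)\sim c_{g,q}\,|\chi_{g,1}|\,e_N=c_{g,q}\,|\chi_{g,N+1}|.
\]

Now put $n=N+1$, and consider the spectral sequence
\[
H^j(\Gamma;E^0_q)\Longrightarrow H^{j+N-q}(\M_{g,n}).
\]
The index $j$ is bounded independently of $N$. So only finitely many pairs $(j,q)$ affect degree $3g-3+n-k$, for fixed $k$. All of these terms are negligible except in the column $j=3g-2$, and no differential joins two terms of that column. The term of the column in degree $3g-3+n-k$ has $q=k$, and it is zero if $k<0$. This proves the stated limits.

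If $g\ge6$, choose $1<t<t_g$. Proposition \ref{prop:adm}(1) and the same spectral sequence bound the Betti number in degree $3g-3+n-k$ by $Ct^{-k}e_N$, uniformly in $n$ and $k$. It vanishes for $k<1-g$ by \cite{Harer}. This gives the exponential decay, and convergence in $\ell^1$. The remaining assertions are in Corollary \ref{cor:constants}.
\end{proof}

\begin{rmk}
A matrix over the group ring of a subgroup of $\Gamma$ has the same von Neumann rank over the subgroup as over $\Gamma$. So the proof applies to any finite index subgroup. In particular, Theorem \ref{thm:main} holds with the same constants for curves with level structure, with $\chi_{g,n}$ replaced by the orbifold Euler characteristic of the cover.
\end{rmk}

\begin{rmk}\label{rmk:genus}
Apart from the choice of $T_0$ and the assumption $g\ge2$, the genus enters only through Proposition \ref{prop:adm}. Some hypothesis is needed there. The Euler characteristic of $A^0$, refined by Hodge weight, is
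\[
\prod_{i=1}^N\bigl(1-2gy-(i-1)y^2\bigr),
\]
and its absolute value at $|y|=1$ is a lower bound for the total Betti number. For $g=1$ and $y=\exp(\pi\sqrt{-1}/3)$, this has order $\sqrt N\,e_N$. In general its growth exponent is the real part of $2gy-y^2$. That has a nondegenerate maximum on the unit circle at $y=1$ exactly when $g\ge3$.
\end{rmk}

This suggests the following, which we have not proved.

\begin{conj}
The limits in Theorem \ref{thm:main} exist, and the convergence holds in $\ell^1(\Z)$, for every $g\ge3$.
\end{conj}

\end{document}
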